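\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\tilde{O}}

\title{Approximate Vertex Connectivity with\\ Polylogarithmic Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edge connectivity of a graph under edge insertions and deletions has been
known since 2000 to be approximable in polylogarithmic time per update. No
comparable result was known for the vertex connectivity $\kappa$. The known
algorithms require $\kappa$ to be small, spend time at least linear in the number
of vertices $n$, or lose a factor polynomial in $\kappa$.

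We give a fully dynamic algorithm that maintains an $O(\log n)$-approximation of
$\kappa$ in polylogarithmic \emph{worst-case} update time, for all values of
$\kappa$. It is randomized and correct with high probability against an oblivious
adversary. The algorithm maintains a random connected dominating set, which it
repairs by sampling an edge from a large fractional matching across a cut,
without reading the cut or computing the matching.
\end{abstract}

\tableofcontents

\section{Introduction}

The vertex connectivity $\kappa(G)$ of an undirected graph $G$ is the least number
of vertices whose removal disconnects $G$ or leaves a single vertex. In a static
graph with $m$ edges, it can be computed in time $m^{1+o(1)}$ \cite{LNP21,CKL22}
and approximated within a factor $O(\log n)$ in time $\Ot(m)$
\cite{CGK14b}.\footnote{Throughout, $\Ot(\cdot)$ hides factors polylogarithmic in
the number of vertices $n$.}

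For dynamic graphs, much more is known about edge connectivity than about vertex
connectivity. Thorup and Karger \cite{TK00} maintain a constant-factor
approximation of the edge connectivity in polylogarithmic amortized time, however
large it is. A $(1+o(1))$-approximation can be maintained in subpolynomial time
\cite{EHL25}. For vertex connectivity, polylogarithmic update time is known for
very small values, such as biconnectivity \cite{HLT01}. Sparsification handles
$3$- and $4$-connectivity in roughly linear time per update \cite{EGIN97}.

Recently, Adena, Henzinger, Kern and Rutschmann \cite{AHKR26} gave an exact
insertions-only algorithm with amortized update time $O(\kappa^4\log^2 n)$. They
also gave conditional lower bounds that rule out exact algorithms with
polylogarithmic running time independent of $\kappa$. This leaves approximation as
the way to match what is known for edges.

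\begin{question}\label{q:main}
Can the vertex connectivity of a fully dynamic graph be approximated within a
polylogarithmic factor in polylogarithmic time per update, regardless of how large
it is?
\end{question}

To our knowledge, the best previous bounds for large $\kappa$ come from two direct
approaches. The first maintains a certificate with $\Ot(n\kappa)$ edges
\cite{AS23} and runs a static algorithm on it every $\Theta(\kappa)$ updates. This
costs $\Ot(n)$ per update for an $O(\log n)$-approximation. The second samples
vertices and tests the sample for connectivity. A $k$-connected graph can require
sampling rate about $1/\sqrt{k}$ to stay connected \cite{CGK14a}, as two cliques
joined by a matching show. This approach therefore loses a factor of about
$\sqrt{\kappa}$.

\paragraph{Our Contribution.} We answer Question~\ref{q:main} positively, with a
worst-case time bound.

\begin{theorem}\label{thm:main}
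Let $G$ be an initially empty simple graph on $n$ vertices that undergoes
polynomially many edge insertions and deletions, chosen by an oblivious adversary.
There is a randomized algorithm that, after a polynomial-time initialization
depending only on $n$, processes each update in worst-case time $\Ot(1)$ and
maintains a number $\tilde\kappa$. With high probability, at all times,
\[
\tilde\kappa\;\le\;\kappa(G)\;\le\;O(\log n)\cdot\tilde\kappa .
\]
\end{theorem}

The approximation factor equals that of the static algorithm of \cite{CGK14b}, and
the update time drops from $\Ot(n)$ to $\Ot(1)$. The algorithm reports a value and
not a separator. We do not know whether a constant factor is possible in the same
time, or whether an adaptive adversary can be handled. We have not optimized
constants or logarithmic factors.

\paragraph{Related Techniques.} Connected dominating sets as certificates of
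vertex connectivity, and their construction in $O(\log n)$ merging rounds, are due
to Censor-Hillel, Ghaffari and Kuhn \cite{CGK14a,CGK14b}. Giving each merging
round its own randomness follows \cite{AGM12,KKM13}. We rebuild levels in the
background at geometric rates and let their congestions add up, as Meierhans,
Probst Gutenberg and Saranurak \cite{MPS25} do for worst-case expander pruning.

Our local matching procedure is a continuous-time variant of the recursive peeling
of Kapralov, Mitrovi\'c, Norouzi-Fard and Tardos \cite{KMNT20}. We analyze it from
scratch because our access to the graph is different. Random colorings that
preserve matchings appear in \cite{CCE16}, and spanning forests of random vertex
subsets in \cite{AS23}. Our main black box is the dynamic minimum spanning forest
algorithm of Meierhans, Probst Gutenberg and Yeh \cite{MPY26}.

\section{Overview}

Fix a threshold $k$. It suffices to distinguish $\kappa\ge k$ from
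$\kappa\le k/O(\log n)$ with constant probability.

\paragraph{Review: Random Connected Dominating Sets.} Suppose that we sample a set
$D$ containing each vertex with probability at most $q$, together with a spanning
subgraph $H$ in which all vertices outside $D$ are leaves. A fixed separator of
size much less than $1/q$ probably avoids $D$, and then $H$ cannot be connected.
So we want a construction with $q=O(\log n)/k$ that yields a connected $H$ whenever
$\kappa\ge k$. This value of $q$ is optimal, because fractional packings of
connected dominating sets can have size $O(k/\log n)$ \cite{CGK14a}.

Start with random \emph{centers}, sampled at rate $O(\log n)/k$, and attach every
other vertex to a neighboring center. Then merge components in $O(\log n)$ rounds.
If $\kappa\ge k$, a component $C$ that is not too small has a matching of size
$\Omega(k)$ to its complement. Mark vertices at rate $O(1/k)$, and let $C$ add a
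matching edge whose outer endpoint is marked. All components share the marks, and
each vertex lies in just one component. Hence a round puts a vertex into $D$ with
probability $O(1/k)$.

\paragraph{One Round per Level.} A fixed update touches $D$ with probability
$O(q)$, and then creates at most one new component. So we can afford $\Ot(k)$ time
for each component created. We keep $O(\log n)$ levels whose periods decrease
geometrically. Each level copies the state of the preceding level, replays the
recent updates and performs a single merging round. The expected number of surplus
components stays proportional to the period. At the last level it is a small
constant.

\paragraph{Sampling from a Matching without Computing It.} The main difficulty is
to find the edge for $C$ in time $\Ot(k)$. Even in a sparse certificate, the cut
can contain $k^2$ edges. Most of them may be incident to a few vertices, which is
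exactly where a small separator would lie. A uniformly random cut edge is
therefore useless.

We instead give every vertex a random lifetime, defined recursively by sampling
neighbors. The weight of an edge is the expected minimum of the lifetimes of its
endpoints. These weights form a large fractional matching, up to a constant
factor. Testing an edge costs roughly $k$ times its weight. We only test edges with
a marked endpoint, so the total cost is $\Ot(k)$.

\paragraph{Reading a Cut through a Minimum Spanning Forest.} The recursion needs
random \emph{cut} edges at vertices that it chooses adaptively. These edges may be
hidden among far more edges that do not cross the cut. We sparsify and orient the
graph so that all out-degrees are $\Ot(k)$, which makes out-edges easy to sample.

For in-edges, we hash the heads into $O(k)$ colors. For each color we keep a
minimum spanning forest in which a spanning forest of $H$ is cheapest and the edges
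of that color have random weights. After $C$ is detached, the successive
replacement edges are the cut edges of that color in random order. An update to
$G$ affects $\Ot(1)$ of these structures. A change to $H$ affects all of them, but
such changes are rare.

\section{Preliminaries}

\paragraph{Graphs.} We write $G_t$ for the graph after $t$ updates and $V$ for its
vertex set. An update changes $\kappa$ by at most one, and $\kappa$ is at most the
minimum degree. An edge \emph{crosses} $C\subseteq V$ if it has exactly one
endpoint in $C$. That endpoint is its \emph{inner} endpoint, and the other is its
\emph{outer} endpoint. The maximum size of a matching in a graph $B$ is $\mu(B)$.

\paragraph{Dynamic Forests.} We use the following results on graphs with
polynomially many vertices.

\begin{fact}[{\cite[Theorem 1.1]{MPY26}}]\label{fact:msf}
There is a randomized algorithm that maintains a minimum spanning forest (MSF)
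under edge insertions and deletions in worst-case time $\Ot(1)$ per update. It
succeeds with high probability at each update.
\end{fact}

\begin{fact}[\cite{KKPS14}]\label{fact:orient}
There is a deterministic algorithm that maintains an orientation of a dynamic
forest with maximum out-degree $O(\log n)$. Each update takes worst-case time
$O(\log n)$ and reorients $O(\log n)$ edges.
\end{fact}

\begin{fact}[\cite{ST83}]\label{fact:trees}
A forest can be maintained deterministically under edge insertions, edge deletions
and connectivity queries in worst-case time $O(\log n)$ per operation.
\end{fact}

We break ties between weights in a fixed order. The MSF is then unique, an update
changes at most two of its edges, and the updates that we feed to
Fact~\ref{fact:msf} do not depend on its coins. We analyze the execution in which
it never errs. By a union bound, the real execution differs from this one with
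polynomially small probability.

\paragraph{Model.} We store all memory in a persistent binary trie \cite{DSST89}.
At the price of a worst-case slowdown of $O(\log n)$, the whole state of a data
structure can then be \emph{copied} in constant time, and the copies can be
modified independently. We describe exponential random variables as real numbers.
Only polynomially many are drawn, and they are only added, scaled and compared, so
$O(\log n)$ bits of precision suffice with high probability.

\section{Local Sampling from a Fractional Matching}\label{sec:local}

Let $B$ be a bipartite multigraph. We call the nodes on one side \emph{tails} and
those on the other side \emph{colors}. For an integer $\Delta\ge1$, we assume the
following access to $B$.
\begin{enumerate}
\item[(A1)] Each tail has $\Delta$ \emph{slots}. Each incident edge occupies its
own slot, and the other slots are empty. A slot can be read in time $\Ot(1)$.
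\item[(A2)] For a color of degree $d$, we can \emph{draw} in time $\Ot(1)$ an
exponential waiting time of rate $d$ and a uniformly random incident edge,
independently of each other and of all earlier draws. If $d=0$, the waiting time is
infinite. The degree $d$ is unknown and may be much larger than $\Delta$.
\end{enumerate}

\begin{lemma}\label{lem:local}
There are independent random variables $\tau_v\in(0,1]$, one for each node of $B$,
with the following properties. For an edge $e$ with endpoints $u$ and $a$, let
\[
\pi_e(\rho)=\Pr[\tau_u>\rho]\Pr[\tau_a>\rho],\qquad
x_e=\E[\min(\tau_u,\tau_a)]=\int_0^1\pi_e(\rho)\,d\rho .
\]
\begin{enumerate}
\item Every node $v$ satisfies $x(v):=\sum_{e\ni v}x_e\le 8$.
\item $\sum_e x_e\ge\mu(B)/32$.
\item If a color $a$ has degree $d$, and $s=\Delta R/(2d)<1$ for some $R>0$, then
$\Pr[\tau_a>s]\le e^{1-R/16}$.
\item For $\rho\in(0,1)$, a procedure $\textsc{Trial}(e,\rho)$ succeeds with
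probability $\pi_e(\rho)$ and takes expected time $\Ot(1+\Delta x_e)$. Different
calls are independent.
\end{enumerate}
\end{lemma}

\subsection{The Lifetime Process}

The process $\textsc{Life}(v)$ runs on the time interval $[0,1]$ and has a counter
that starts at zero. Each edge at $v$ \emph{fires} at the times of its own Poisson
process of rate one. When an edge $vw$ fires at time $s$, we do the following.
\begin{enumerate}
\item Run a new independent copy of $\textsc{Life}(w)$ until it dies or reaches
time $s/4$.
\item Add the duration of that run to the counter.
\item If the counter is now at least $s/4$, then $v$ \emph{dies} at time $s$.
\end{enumerate}
Let $\tau_v$ be the time of death, or $1$ if $v$ does not die. If $B$ has maximum
degree $d$, the expected number of runs at recursion depth $i$ is at most
$\prod_{l<i}(d\,4^{-l})$. This is summable over $i$, so the process is well
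defined.

To implement a color, we use (A2). To implement a tail, we let its slots fire at
total rate $\Delta$ and ignore the empty ones. The procedure
$\textsc{Trial}(e,\rho)$ runs new copies of $\textsc{Life}$ for both endpoints of
$e$, processing their firings together in order of time. It fails as soon as one of
them dies, and it succeeds if both are alive at time $\rho$.

\subsection{Analysis of the Lifetime Process}

For $s\in[0,1]$, define
\[
g_v(s)=\E[\min(\tau_v,s)],\qquad f_v(s)=\sum_{e=vw}g_w(s/4).
\]
Both functions are continuous, nondecreasing and concave, and both vanish at zero.
Let $S(s)$ be the counter of $v$ at time $s$, where we keep adding to it after $v$
has died. The next two claims say that $v$ dies at about the time when $f_v$
reaches a constant.

\begin{claim}\label{clm:upper}
For $s\in(0,1]$, we have $\Pr[\tau_v\ge s]\le e^{1-f_v(s)}$.
\end{claim}
\begin{proof}
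If $\tau_v\ge s$, then almost surely $S(s)<s/4$. The variable $S(s)$ is the sum of
the marks of a Poisson process, and each mark lies in $[0,s/4]$. By concavity,
$\E[S(s)]=\int_0^s f_v(r)\,dr\ge s f_v(s)/2$. The exponential formula for Poisson
processes and the bound $1-e^{-z}\ge z/2$ on $[0,1]$ give
\[
\E\big[e^{-4S(s)/s}\big]\le e^{-2\E[S(s)]/s}\le e^{-f_v(s)} .
\]
The claim follows from Markov's inequality.
\end{proof}

\begin{claim}\label{clm:lower}
If $f_v(s)\le1/8$, then $v$ dies by time $s$ with probability at most $1/2$.
\end{claim}
\begin{proof}
At every firing up to time $s$, let the recursive copy run until it dies or reaches
time $s/4$. This can only increase the increments. The new counter $S'$ is a
compound Poisson process on $[0,s]$ with $\E[S'(r)]=r f_v(s)$. As in the martingale
proof of the ballot theorem, $S'(r)/r$ is a nonnegative martingale when $r$
decreases. Apply Doob's inequality on $[r_0,s]$ and let $r_0$ tend to zero. The
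probability that $S'(r)\ge r/4$ for some $r\in(0,s]$ is then at most
$4f_v(s)\le1/2$.
\end{proof}

\begin{claim}\label{clm:cost}
$\textsc{Trial}(e,\rho)$ takes expected time $\Ot(1+\Delta x_e)$.
\end{claim}
\begin{proof}
Consider a run of duration $\lambda$. Its counter is below $\lambda/4$ before the
last firing, and that firing adds at most $\lambda/4$. The counter equals the total
duration of the child runs, which is therefore at most $\lambda/2$. By induction,
the run and all its descendants have total duration at most $2\lambda$.

The two initial runs of the trial each have duration $\min(\tau_u,\tau_a,\rho)$. So
the expected total duration of all runs is at most $4x_e$. Let $\Phi$ be the number
of slot firings processed in tail runs, including those of empty slots. Slots fire
at rate $\Delta$, so optional stopping gives $\E[\Phi]\le4\Delta x_e$.

There are at most $\Phi+1$ color runs. At most $\Phi$ tail runs contain a slot
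firing. A tail run without one, other than the initial run, survives to its time
limit $s/4$ and thus kills its parent. So there is at most one such run per color
run. Hence there are $O(1+\Phi)$ runs, and also $O(1+\Phi)$ firings. Each run makes
at most one draw beyond the firings it processes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Claim~\ref{clm:upper} and continuity give $\Pr[f_v(\tau_v)>z]\le e^{1-z}$ for all
$z>0$, so $\E[f_v(\tau_v)]\le2$. Concavity gives $g_w(s)\le4g_w(s/4)$. Thus
\[
x(v)=\E\Big[\sum_{e=vw}g_w(\tau_v)\Big]\le4\,\E[f_v(\tau_v)]\le8 ,
\]
which is Item 1.

For Item 2, we show that every edge $e$ has an endpoint $v$ with $x(v)\ge1/16$.
Suppose that an endpoint $v$ has $f_v(1)\ge1/8$, and choose $s$ with $f_v(s)=1/8$.
By Claim~\ref{clm:lower},
\[
x(v)\ge\Pr[\tau_v\ge s]\sum_{e'=vw}g_w(s)\ge\tfrac12 f_v(s)=\tfrac1{16}.
\]
Otherwise, by the same claim, each endpoint has lifetime $1$ with probability at
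least $1/2$, so $x_e\ge1/4$. Summing over a maximum matching gives
$2\sum_e x_e=\sum_v x(v)\ge\mu(B)/16$.

For Item 3, a tail $u$ cannot die before its first slot firing. Hence
$g_u(r)\ge(1-e^{-\Delta r})/\Delta\ge\frac12\min(r,1/\Delta)$. Since $s<1$ means
$d>\Delta R/2$, we get
\[
f_a(s)\ge\frac d2\min\Big(\frac s4,\frac1\Delta\Big)
=\min\Big(\frac{\Delta R}{16},\frac d{2\Delta}\Big)\ge\frac R{16},
\]
and Claim~\ref{clm:upper} applies. Item 4 follows from the definition of
\textsc{Trial} and Claim~\ref{clm:cost}.
\end{proof}

\section{Sampling an Edge across a Dynamic Cut}\label{sec:sampler}

The data structure of this section stores the dynamic graph $G$ and a dynamic
forest $T$ on $V\cup\{r\}$, where $r$ is an additional root vertex. At query time,
$T$ is a spanning tree. A query names a component $C$ of $T-r$ by the edge that
joins it to $r$.

\begin{theorem}[Cut Sampler]\label{thm:sampler}
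Let $21000\le k\le n$ and $p=21000/k$. There is a data structure that initially
\emph{marks} each vertex independently with probability $p$. It processes an update
to $G$ in worst-case time $\Ot(1)$ and an update to $T$ in worst-case time
$\Ot(k)$. It supports a query $\textsc{Sample}(C)$, which leaves its state
unchanged. If the updates and $C$ are independent of the randomness of the data
structure, then the following hold.
\begin{enumerate}
\item The query takes expected time $\Ot(k)$. It returns either nothing or an edge
of $G$ that crosses $C$ and has a marked outer endpoint.
\item Each $u\in C$ is the inner endpoint of the returned edge with probability at
most $16p$.
\item If the edges crossing $C$ contain a matching of size at least $k/4$, then an
edge is returned with probability at least $0.9$.
\end{enumerate}
\end{theorem}

\subsection{The Data Structure}

We store $T-r$ in the structure of Fact~\ref{fact:trees}, so that we can test
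membership in $C$.

\paragraph{Colors and Arcs.} Let $K=200k$. Choose $h:V\to[K]$ uniformly at random,
independently of the marks. Define a graph on $V\times[K]$ that contains, for each
edge $uv$ of $G$, the edge between $(u,h(v))$ and $(v,h(u))$. We maintain its MSF
$F$ under fixed weights, and we orient $F$ by Fact~\ref{fact:orient} with
out-degree at most $b=O(\log n)$.

An edge of $F$ directed from $(u,h(v))$ to $(v,h(u))$ defines an \emph{arc}
$u\to v$ with \emph{tail} $u$, \emph{head} $v$ and \emph{color} $h(v)$. Every arc
is an edge of $G$. A vertex is the tail of at most $b$ arcs of each color. An
update to $G$ creates or removes $O(\log n)$ arcs. The set of arcs depends only on
$h$ and the updates to $G$.

For a query $C$, let $B$ be the bipartite multigraph between $V$ and $[K]$ that has
an edge from $u$ to $h(v)$ for every arc $u\to v$ crossing $C$, in either
direction. We identify the edges of $B$ with these arcs. Note that $B$ is
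independent of the marks.

\paragraph{Enumerators.} For each color $a$ we keep two instances of
Fact~\ref{fact:msf}. The \emph{full} instance holds all arcs of color $a$. The
\emph{marked} instance holds the arcs of color $a$ that have at least one marked
endpoint. When an arc enters an instance, it receives a new exponential weight of
rate one, called its \emph{rank}. Every instance also contains $T$, whose edges are
lighter than all arcs.\footnote{To avoid parallel edges, attach the arcs to pendant
copies of the vertices, joined to the originals by edges of least weight.}

An update to $G$ causes $O(\log n)$ updates to these instances, and an update to
$T$ causes $2K$. This gives the claimed update times.

\begin{claim}\label{clm:stream}
Fix an instance and a query $C$. We can simulate on $[0,\infty)$ a Poisson process
in which each arc of the instance that crosses $C$ fires at rate one. The firings
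are produced in order, in time $\Ot(1)$ each. Given the arcs and the marks, the
processes of different instances are independent.
\end{claim}
\begin{proof}
Copy the instance and delete the edge of $T$ between $r$ and $C$. The rest of $T$
has two components, one of which is $C$. So the edge that enters the MSF is the
crossing arc of least rank, if there is one. Deleting that arc reveals the next
one, and so on. Thus we can list the crossing arcs by increasing rank, in time
$\Ot(1)$ each.

Use the rank of an arc as its first firing time, and generate the later firings
with new randomness. Specifically, suppose that $i$ arcs have fired so far. Draw a
waiting time of rate $i$. If it ends before the next rank in the list, fire a
uniformly random one of the $i$ arcs. Otherwise, fire the next arc of the list at
its rank. By memorylessness, this is the required process.
\end{proof}

We now have the access to $B$ assumed in Section~\ref{sec:local}, with $\Delta=Kb$.
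For (A1), slot $(a,i)$ of $u$ holds the $i$-th out-edge of $(u,a)$ if that edge
exists and its arc crosses $C$. For (A2), a draw returns the next gap and the next
arc of the process of the full instance of color $a$. These pairs are independent
and identically distributed.

\paragraph{The Query.} Let $R=\lceil64\ln n\rceil$. The query $\textsc{Sample}(C)$
performs the following steps for every color $a$.
\begin{enumerate}
\item Make $R$ draws at $a$. Let $\theta_a$ be the sum of their waiting times, and
set the \emph{horizon} $\rho_a=\min(1,\Delta\theta_a)$.
\item Run the process of the marked instance of color $a$ on $[0,\rho_a)$. Whenever
an arc $e$ with a marked outer endpoint fires, say at time $\rho$, call
$\textsc{Trial}(e,\rho)$.
\end{enumerate}
If some trial succeeds, the query returns the arc of the first such trial. The
horizons keep colors of very large degree from causing too many trials.

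\subsection{Analysis of the Cut Sampler}

\begin{claim}\label{clm:matching}
If the edges of $G$ crossing $C$ contain a matching of size at least $k/4$, then
$\mu(B)\ge k/8$ with probability at least $0.98$ over $h$.
\end{claim}
\begin{proof}
Fix such a matching $M$ of size $\lceil k/4\rceil$. It has at most $k$ endpoints.
Call an edge of $M$ \emph{spoiled} if one of its endpoints has the same color as
another endpoint of $M$. This happens with probability at most $2k/K=0.01$. By
Markov's inequality, with probability at least $0.98$ at least half of $M$ is
unspoiled.

Let $uv\in M$ be unspoiled. The forest $F$ contains a path from $(u,h(v))$ to
$(v,h(u))$. The first coordinates along this path form a walk in $G$ from $u$ to
$v$ whose colors alternate between $h(u)$ and $h(v)$. Some edge of the walk crosses
$C$. It is an arc whose two endpoints have these two colors. Different unspoiled
edges use disjoint pairs of colors. The resulting arcs therefore have distinct
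tails and distinct colors, and they form a matching in $B$.
\end{proof}

Fix $B$. Let $d_a$ be the degree of color $a$, and let $x_e$ and $\pi_e$ be as in
Lemma~\ref{lem:local}. For an arc $e$ of color $a$, define
$\tilde x_e=\int_0^{\rho_a}\pi_e(\rho)\,d\rho\le x_e$.

\begin{claim}\label{clm:horizon}
With probability at least $0.99$, we have $\sum_e\tilde x_e\ge\sum_e x_e-1$.
\end{claim}
\begin{proof}
Let $d_a>0$. The probability that $\theta_a<R/(2d_a)$ is the probability that a
Poisson variable of mean $R/2$ is at least $R$. This is at most
$(e/4)^{R/2}\le n^{-12}$. So with probability at least $0.99$, every such color has
$\rho_a\ge\min(1,s_a)$, where $s_a=\Delta R/(2d_a)$.

If $s_a\ge1$, then $\tilde x_e=x_e$ for all arcs of color $a$. Otherwise, Item 3 of
Lemma~\ref{lem:local} gives $x_e-\tilde x_e\le\Pr[\tau_a>s_a]\le 3n^{-4}$. There
are at most $n^2$ arcs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
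The horizons use only the full instances, so they are independent of the marks.
Condition on $B$, the horizons and the marks. For an arc $e$ with a marked outer
endpoint, the number of successful trials is Poisson with mean $\tilde x_e$. These
numbers are independent across arcs.

We also use the following bound. For each vertex $v$, the crossing arcs with tail
$v$ meet at one node of $B$, and those with head $v$ meet at the node $h(v)$. So
the crossing arcs incident to $v$ have total $x$-weight at most $16$.

\underline{Item 1:} Computing the horizons takes time $\Ot(KR)$. An arc belongs to
its marked instance with probability at most $2p$. Also,
$\E[d_a\rho_a]\le\Delta d_a\E[\theta_a]=\Delta R$ when $d_a>0$. Thus the marked
instances fire at most $2pK\Delta R$ times in expectation. Each arc is tried at
most $p$ times in expectation, and $\sum_e x_e\le8K$. By Item 4 of
Lemma~\ref{lem:local}, the expected total time is
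$\Ot(KR+pK\Delta R+p\Delta K)$. This is $\Ot(k)$, because $pK=O(1)$ and
$\Delta=\Ot(k)$.

\underline{Item 2:} The expected number of successful trials on arcs with inner
endpoint $u$ is at most $p$ times their total $x$-weight, which is at most $16p$.

\underline{Item 3:} By Claims~\ref{clm:matching} and~\ref{clm:horizon} and Item 2
of Lemma~\ref{lem:local}, with probability at least $0.97$ we have
$\sum_e\tilde x_e\ge k/256-1\ge k/300$. Fix $B$ and horizons for which this holds.
For $w\notin C$, let $z_w\le16$ be the total $\tilde x$-weight of the arcs with
outer endpoint $w$. Then $1-e^{-z_w}\ge z_w/17$. Averaging over the marks, the
probability that no trial succeeds is
\[
\prod_{w\notin C}\big(1-p(1-e^{-z_w})\big)
\le\exp\Big(-\frac p{17}\sum_{w\notin C}z_w\Big)\le e^{-4}<0.02 .\qedhere
\]
\end{proof}

\section{Worst-Case Dynamic Vertex Connectivity}\label{sec:dynamic}

Let $\alpha=8\cdot10^9\ln n$. Theorem~\ref{thm:main} will follow from a test for a
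single threshold.

\begin{theorem}[Threshold Test]\label{thm:test}
For every integer $k$ with $\alpha\le k\le n-1$, there is an algorithm with
worst-case update time $\Ot(1)$ that accepts or rejects after each update. For each
fixed $t$, it accepts at time $t$ with probability at least $2/3$ if
$\kappa(G_t)\ge k$, and with probability at most $1/3$ if
$\kappa(G_t)\le k/\alpha$.
\end{theorem}

\subsection{The Level Scheme}

\paragraph{Parameters.} Let $q=2\cdot10^6\ln n/k\le1/4000$ and
$P=\lfloor1/(400q)\rfloor\ge10$. Starting from $P$, repeatedly multiply by $3/2$
and round up. Let $P_0>\dots>P_L=P$ be the terms of this sequence that are at most
$nk/12$. Then
\begin{equation}\label{eq:periods}
1.5P_j\le P_{j-1}\le1.55P_j,\qquad P_0\ge nk/19,\qquad L+1\le5\ln n,\qquad
k=O(P\log n).
\end{equation}

Each vertex becomes a \emph{center} independently with probability $4\ln n/k$. Each
level $j\in\{0,\dots,L\}$ has its own independent cut sampler from
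Theorem~\ref{thm:sampler}, with marked set $Y_j$.

\paragraph{States.} The \emph{base state} consists of the graph, the $L+1$
samplers, and sorted lists of the neighbors of each vertex among the centers and in
each $Y_j$. In the base state, $T$ has no edges. We update the base state
immediately after each update to $G$, in time $\Ot(1)$, and we keep a log of all
updates.

A \emph{version} is such a state together with a spanning subgraph $H\subseteq G$,
called the \emph{backbone}. It is the union of two sets of edges.
\begin{itemize}
\item Every non-center with a neighboring center has a \emph{home edge} to the
first such center, in a fixed order of $V$.
\item \emph{Connectors} are chosen by the procedure below. A connector stays until
it is deleted from $G$.
\end{itemize}

In a version, $T$ is the MSF of $H$ together with edges from $r$ to all vertices.
The edges at $r$ are heavier than those of $H$, and among them the edges to centers
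are lightest. Thus the components of $T-r$ are those of $H$. Each of them has one
\emph{representative} adjacent to $r$, which is a center if the component contains
one. We pass every change of $T$ to all samplers. Changing one edge of $H$
therefore takes time $\Ot(k)$.

\paragraph{Building a Version.} At each time $t_j\ge0$ divisible by $P_j$, level
$j$ starts to build a version for the graph $G_{t_j}$.
\begin{enumerate}
\item If $j=0$, copy the base state and create the home edges and $T$. Otherwise,
copy the most recently published version of level $j-1$ and replay the logged
updates up to time $t_j$, maintaining $H$ and $T$.
\item For every component $C$ of $H$, try to find a crossing edge as follows. If
the representative $z$ of $C$ is a center, inspect up to $k$ neighbors of $z$ in
$Y_j$, and take the edge to the first one outside $C$. If this gives no edge, call
$\textsc{Sample}(C)$ in the sampler of level $j$.
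\item After all components have been processed, add the edges found to $H$ as
connectors.
\end{enumerate}

The construction receives $W$ steps during each of the next $P_j$ updates, where
$W=\Ot(1)$ is fixed below. The version is \emph{published} at time $t_j+P_j$,
before any construction starts at that time. It is declared \emph{void} if the
construction has not finished, or if the version to be copied is void or does not
exist.

The test accepts if the most recently published version of level $L$ is not void
and has a connected backbone. Otherwise it rejects. Its worst-case update time is
$\Ot(LW)=\Ot(1)$ by construction.

\subsection{Analysis of the Level Scheme}

Fix a time $t$. The answer at time $t$ comes from a chain of versions, one per
level, with start times $t_0\le\dots\le t_L$. With $t_{L+1}=t$, these times are
$t_j=P_j(\lfloor t_{j+1}/P_j\rfloor-1)$. They are deterministic, and by
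\eqref{eq:periods},
\begin{equation}\label{eq:lag}
t_{j+1}-t_j<2P_j,\qquad t-t_j<6P_j .
\end{equation}
If $t_0<0$, the test rejects. Otherwise, we analyze the \emph{ideal chain}, in
which these $L+1$ constructions run without time limits. The real chain agrees with
it up to the first construction that exceeds its limit, and in that case the test
rejects.

Along the ideal chain, nothing reads the marks or the outputs of sampler $j$ before
Step 2 of level $j$. So the updates it has received by then, and the components on
which it is queried, are independent of its randomness. Hence
Theorem~\ref{thm:sampler} applies to each query, conditioned on the centers and on
the randomness of the levels before $j$.

Let $D$ consist of the centers, the sets $Y_0,\dots,Y_L$, and the inner endpoints
of all edges returned by \textsc{Sample} along the ideal chain. Every connector has
both endpoints in $D$.

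\begin{claim}\label{clm:spread}
Every vertex lies in $D$ with probability at most $q$. Every fixed update replayed
along the chain changes $H$ with probability at most $2q$. In that case it changes
$O(1)$ edges of $H$ and creates at most one additional component.
\end{claim}
\begin{proof}
At each level, a vertex lies in exactly one queried component. By Item 2 of
Theorem~\ref{thm:sampler}, it lies in $D$ with probability at most
$4\ln n/k+(L+1)(p+16p)\le q$.

An update to $uv$ affects $H$ only if $uv$ is a connector or has a center as an
endpoint. Either way, $u$ or $v$ lies in $D$. At most one vertex changes its home
edge, and at most one edge leaves $H$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $\kappa(G_t)\le k/\alpha$, the test accepts with probability at most $0.01$.
\end{lemma}
\begin{proof}
By \eqref{eq:lag}, $\kappa(G_{t_L})\le k/\alpha+2P\le1/(100q)<n-1$. So there is a
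fixed, possibly empty set $X$ with $|X|\le1/(100q)$ such that $G_{t_L}-X$ is
disconnected. By Claim~\ref{clm:spread}, $X$ avoids $D$ with probability at least
$0.99$. In that case, the only backbone edge at a vertex of $X$ is its own home
edge. If the final backbone $H$ were connected, then $H-X$ would be connected too.
This is impossible, since $H\subseteq G_{t_L}$.
\end{proof}

From now on, assume that $\kappa(G_t)\ge k$. Then $G_t$ has at least $nk/2$ edges,
so $t\ge nk/2\ge6P_0$ and $t_0\ge0$. Let $N_j^-$ and $N_j$ be the number of
components of $H$, minus one, before Step 2 and after Step 3 of level $j$.

The graph $G_{t_j}$ may have small connectivity. The next claim shows that most
components still merge, because too few updates remain to repair many small cuts.

\begin{claim}\label{clm:progress}
For every level $j$, we have $\E[N_j]\le0.55\,\E[N_j^-]+0.9\,qP_j$.
\end{claim}
\begin{proof}
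Call a component $C$ \emph{disturbed} if more than $k/4$ of the updates in
$(t_j,t]$ have an endpoint in $C$. By \eqref{eq:lag}, there are at most
$48P_j/k\le qP_j$ disturbed components.

Every vertex of an undisturbed component has degree at least $3k/4$ in $G_{t_j}$.
If such a component has no center, then its vertices have no neighboring center, as
otherwise they would have home edges. The expected number of vertices of degree at
least $3k/4$ with no neighboring center is at most
$n(1-4\ln n/k)^{3k/4}\le n^{-2}\le qP_j$.

Call $C$ \emph{good} if it is undisturbed, contains a center and has at most $n/2$
vertices. At most one component has more than $n/2$ vertices. So the expected
number of good components is at least $\E[N_j^-]-2qP_j$. We show that a good
component finds an edge with probability at least $0.9$.
\begin{itemize}
\item \underline{If $|C|<k/2$:} The representative is a center with at least $k/4$
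neighbors outside $C$. One of them lies in $Y_j$ with probability at least
$1-(1-p)^{k/4}\ge0.9$. The inspection then finds an edge, because fewer than $k/2$
neighbors lie in $C$.
\item \underline{If $|C|\ge k/2$:} Both $C$ and $V\setminus C$ have at least $k/2$
vertices. A set of fewer than $k/2$ vertices covering all edges of $G_t$ that cross
$C$ would therefore disconnect $G_t$. By K\H{o}nig's theorem, these edges contain a
matching of size at least $k/2$. Since $C$ is undisturbed, at least $k/4$ of its
edges belong to $G_{t_j}$. Item 3 of Theorem~\ref{thm:sampler} applies.
\end{itemize}

If $s$ components find an edge, the number of components drops by at least $s/2$.
Hence $\E[N_j]\le\E[N_j^-]-0.45\,(\E[N_j^-]-2qP_j)$.
\end{proof}

\begin{claim}\label{clm:components}
For every level $j$, we have $\E[N_j^-]\le60qP_j$ and $\E[N_j]\le34qP_j$.
\end{claim}
\begin{proof}
The first bound implies the second by Claim~\ref{clm:progress}. For $j=0$, the
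first bound follows from $n\le19P_0/k\le qP_0$. For $j\ge1$, fewer than $2P_{j-1}$
updates are replayed. By Claim~\ref{clm:spread}, induction and \eqref{eq:periods},
\[
\E[N_j^-]\le\E[N_{j-1}]+4qP_{j-1}\le38\cdot1.55\,qP_j\le60qP_j .\qedhere
\]
\end{proof}

\begin{claim}\label{clm:time}
In the ideal chain, the construction at level $j$ takes expected time $\Ot(P_j)$.
\end{claim}
\begin{proof}
At level $0$, Step 1 takes time $\Ot(nk)=\Ot(P_0)$. At a level $j\ge1$, it replays
$O(P_j)$ updates. By Claim~\ref{clm:spread}, each takes expected time
$\Ot(1+qk)=\Ot(1)$.

Steps 2 and 3 take expected time $\Ot(k)$ per component. By
Claim~\ref{clm:components}, their expected total time is $\Ot(k(1+qP_j))$. This is
$\Ot(P_j)$ by \eqref{eq:periods}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Choose $W=\Ot(1)$ so that the bound in Claim~\ref{clm:time} is at most
$WP_j/(10(L+1))$ for every $j$. Suppose that $\kappa(G_t)\ge k$. By Markov's
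inequality and a union bound, all constructions of the chain finish in time with
probability at least $0.9$. By Claim~\ref{clm:components}, the final backbone of
the ideal chain is disconnected with probability at most
$\E[N_L]\le34qP\le0.085$. So the test accepts with probability at least $0.815$.

Lemma~\ref{lem:sound} covers the case $\kappa(G_t)\le k/\alpha$. Both bounds leave
room for the polynomially small probability of an error in Fact~\ref{fact:msf}.
\end{proof}

\subsection{From Thresholds to an Estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every power of two $k\in[\alpha,n-1]$, run $O(\log n)$ independent copies of
the test of Theorem~\ref{thm:test} and take their majority. By a Chernoff bound and
a union bound, the following holds with high probability at all times: every
threshold $k\le\kappa(G)$ is accepted, and every threshold $k\ge\alpha\kappa(G)$ is
rejected. We also maintain whether $G$ is connected, using Fact~\ref{fact:msf}.

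If some threshold is accepted, output $\tilde\kappa=k^*/\alpha$, where $k^*$ is the
largest one. Otherwise, output $1$ if $G$ is connected and $0$ if it is not. In
every case, $\tilde\kappa\le\kappa(G)$.

If $\kappa(G)\ge2\alpha$, then the largest power of two not exceeding $\kappa(G)$
is accepted, so $\tilde\kappa\ge\kappa(G)/(2\alpha)$. If $1\le\kappa(G)<2\alpha$,
then $\tilde\kappa\ge1$. Thus $\kappa(G)\le2\alpha\tilde\kappa$ at all times.

There are $O(\log^2n)$ tests, each with worst-case update time $\Ot(1)$. The
initialization only draws the centers, marks and colors and sets up polynomially
many data structures on edgeless graphs.
\end{proof}

\end{document}
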